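# Automatic groups, amenable subgroups and C\*-simplicity

Claude

*Autonomous unpublished manuscript*

> **Abstract.** Let $\Gamma$ be a biautomatic group with no free abelian subgroup of infinite rank. We prove that the quotient of $\Gamma$ by its amenable radical has simple reduced C\*-algebra. If $\Gamma$ has finite rational cohomological dimension, then the radical is finitely generated and virtually abelian, and $\Gamma$ is C\*-simple exactly when its nontrivial conjugacy classes are infinite. The main step holds for every infinite automatic group: up to finite index, its amenable uniformly recurrent subgroups consist of elements commuting with powers of a single element of infinite order. It follows that every infinite simple automatic group is C\*-simple.

## §1. Introduction.

Automatic and biautomatic structures [7] give one combinatorial framework for many kinds of nonpositive curvature. Cartwright and Shapiro [3] found biautomatic structures on the $\widetilde A_n$-groups, which act simply transitively on the vertices of affine buildings. Such structures are now known for uniform lattices in all buildings [21], for systolic groups [11] and for Helly groups [4]. One wants to know how much of the behaviour of lattices follows from the automaton alone. The basic results are those of Gersten and Short [9] on centralizers and polycyclic subgroups. Later ones concern central quotients [19] and commensurators of abelian subgroups [15], [24]. Amenable subgroups have been harder to reach, as have groups which are only automatic. For instance, Thompson's group $F$ has only just been shown not to be automatic [25].

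A group is *C\*-simple* if its reduced C\*-algebra is simple. This is a strong form of nonamenability. Powers [22] proved it for nonabelian free groups. It is known for linear groups with trivial amenable radical (see [2]), for acylindrically hyperbolic groups with no nontrivial finite normal subgroup [6], and for many groups acting on cube complexes [12]. Operator algebras attached to $\widetilde A_2$-groups have been studied since [23], and Le Bars, Leibtag and Vigdorovich [16] recently proved a stronger property, selflessness, for groups acting freely and cocompactly on buildings of type $\widetilde A_2$ or $\widetilde C_2$. Each of these results uses a linear representation or a particular geometry. A C\*-simple group has trivial amenable radical, but Le Boudec [17] showed that the converse fails, even for finitely generated groups acting on trees.

Here we prove the converse for every biautomatic group with no free abelian subgroup of infinite rank (Theorem 2). As far as we know, no biautomatic group with such a subgroup has been found. When the rational cohomological dimension is finite, we also show that the radical is finitely generated and virtually abelian, so that C\*-simplicity is equivalent to the infinite conjugacy class property (Theorem 3). Both results come from Theorem 1, which locates the amenable uniformly recurrent subgroups of an arbitrary automatic group and needs no further hypothesis. One consequence is that a just-infinite automatic group is virtually abelian or C\*-simple.

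We have not been able to remove the hypothesis on abelian subgroups from Theorem 2. For a general automatic group, our argument only reduces the question to centralizers. It produces no free subgroups, so it does not settle the Tits alternative.

Several ideas in the proof come from elsewhere. The space of forests in §3 is an analogue of the subshifts attached to hyperbolic groups in [5], and its rays are related to the boundary of [20]. Contracting a measure fixed by an amenable subgroup is a standard device in Furstenberg's boundary theory; see [8]. Loops in an automaton are used to find commuting elements in [15]. The counting in Lemma 5 is familiar from finite-to-one codes [18].

In §2 we collect what we need about C\*-simplicity. In §3 we build a compact $\Gamma$-space from an automatic structure, and in §4 we use it to prove Theorem 1. Biautomaticity is used only in §5. Operator algebras enter only through the two theorems quoted in §2.

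## §2. Review of C\*-simple groups.

All groups are countable, and the trivial group counts as C\*-simple. The *amenable radical* $R(G)$ is the largest amenable normal subgroup of $G$. If $N$ is normal in $G$, then $R(N)=N\cap R(G)$.

The subgroups of $G$ form a compact subset of $\{0,1\}^G$, on which $G$ acts by conjugation. A *uniformly recurrent subgroup*, or *URS*, is a minimal nonempty closed invariant set of subgroups [10]. It is *amenable* if its members are amenable, and *trivial* if its only member is the trivial subgroup. We say that it *lies in* $N$ if all its members are contained in $N$. A normal subgroup is a URS with one member.

**Theorem** (Kennedy [13]). *A group is C\*-simple if and only if it has no nontrivial amenable URS.*

A subgroup $H\le G$ is *confined* if some finite set $P\subset G\setminus\{1\}$ meets every conjugate of $H$. Equivalently, the trivial subgroup is not a limit of conjugates of $H$. A limit of amenable subgroups is amenable, since each of its finitely generated subgroups is contained in one of them. Kennedy's theorem therefore also says that $G$ is C\*-simple if and only if it has no amenable confined subgroup.

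**Theorem** (Breuillard, Kalantar, Kennedy and Ozawa [2, Theorem 1.4]). *Let $N$ be normal in $G$. Then $G$ is C\*-simple if and only if both $N$ and its centralizer $C_G(N)$ are C\*-simple.*

Let $\mathcal C$ be the class of groups $G$ for which $G/R(G)$ is C\*-simple. It contains all amenable groups, and it is closed under quotients by amenable normal subgroups.

**Lemma 1.**

(a) *Normal subgroups of groups in $\mathcal C$ are in $\mathcal C$.*

(b) *If $N$ and $G/N$ are in $\mathcal C$, so is $G$.*

(c) *The union of an increasing sequence of groups in $\mathcal C$ is in $\mathcal C$.*

(d) *If every amenable URS of $G$ lies in some normal subgroup belonging to $\mathcal C$, then $G\in\mathcal C$.*

**Proof.** (a) If $N$ is normal in $G$, then $N/R(N)$ embeds as a normal subgroup of $G/R(G)$.

(b) After dividing by $R(G)$ we may assume that $R(G)=1$. Then $N$ is C\*-simple, so it has trivial centre. Thus $C_G(N)$ embeds as a normal subgroup of $G/N$, and belongs to $\mathcal C$ by (a). It is also normal in $G$, so its radical is trivial. Hence it is C\*-simple, and so is $G$.

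(c) Let $G=\bigcup G_n$. Again we may assume that $R(G)=1$. Suppose that $H$ is amenable and that the finite set $P\subset G\setminus\{1\}$ meets all its conjugates. Take $n$ so large that $P\subset G_n$. If $P$ were disjoint from $R(G_n)$, the image of $H\cap G_n$ would be an amenable confined subgroup of $G_n/R(G_n)$, which is impossible. So some $p\in P$ belongs to $R(G_n)$ for infinitely many $n$. The normal closure of $p$ in $G$ is then an increasing union of amenable groups. This contradicts $R(G)=1$.

(d) Suppose that $G/R(G)$ has a nontrivial amenable URS $\mathcal H$. The preimages of its members form an amenable URS of $G$, which lies in a normal subgroup $N\in\mathcal C$. Since $N\supset R(G)$, we have $R(N)=R(G)$. The members of $\mathcal H$ are then amenable confined subgroups of the C\*-simple group $N/R(N)$, which is impossible. ∎

## §3. The forests of an automatic group.

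In this section $\Gamma$ is an infinite automatic group. By [7, Theorems 2.3.5 and 2.5.1, Lemma 2.3.9], there are a finite symmetric generating set, a regular language $L$ over it, and a constant $k$ with the following properties. Evaluation $u\mapsto\bar u$ is a bijection $L\to\Gamma$. If $u,u'\in L$ and $d(\bar u,\bar u')\le1$, then the lengths of $u$ and $u'$ differ by at most $k$, and $d(u(t),u'(t))\le k$ for all $t$. Here $d(g,g')=|g^{-1}g'|$ is the word metric, and $u(t)$ is the value of the prefix of length $t$, or $\bar u$ if $t$ exceeds the length of $u$.

Take a deterministic automaton accepting $L$, and delete all states which lie on no accepting path. This leaves a finite labelled directed graph $M$ with state set $S$ and start state $s_0$. Paths in $M$ are always directed. The *value* $\bar w\in\Gamma$ of a path $w$ is the product of its labels.

**Lemma 2.** *Two paths in $M$ with the same initial state, the same terminal state and the same value are equal. In particular, the value of a nonempty loop has infinite order.*

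**Proof.** Complete both paths to accepting paths by adding the same prefix and the same suffix. The resulting words of $L$ have the same value, so they coincide. ∎

A *ray* is a left-infinite path $\rho=\cdots e_3e_2e_1$ in $M$. We write
$$\rho[t]=\bar e_t\cdots\bar e_1$$
for the value of its last $t$ edges, with $\rho[0]=1$.

A *node* is an element of $\Gamma\times S$. For each $g\in\Gamma$ and each edge $e$ from $s$ to $s'$, we draw an *arrow* over $e$ from $(g,s)$ to $(g\bar e,s')$. The group $\Gamma$ acts on nodes and arrows by left multiplication. It therefore acts by homeomorphisms on the compact metrizable space of subsets of $\Gamma\times S$.

**Lemma 3.** *There are a constant $K$ and a nonempty compact $\Gamma$-invariant family $X$ of subsets of $\Gamma\times S$ such that each $\xi\in X$ has the following properties.*

(1) *The set $\xi$ is nonempty, and every arrow which starts in $\xi$ ends in $\xi$.*

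(2) *Every node of $\xi$ is the end of exactly one arrow which starts in $\xi$. Following these arrows backwards gives a ray in $M$, called the ray of that node in $\xi$.*

(3) *If $(g,s),(g',s')\in\xi$ have rays $\rho,\rho'$, then for all $t\ge0$,*
$$\bigl|\rho[t]\,g^{-1}g'\,\rho'[t]^{-1}\bigr|\le K\bigl(d(g,g')+1\bigr).$$

**Proof.** Let $\xi_0$ be the set of nodes $(\bar w,s)$, where $w$ is a path from $s_0$ to $s$. By Lemma 2, each node of $\xi_0$ comes from just one path. So $\xi_0$ satisfies (1), and every node of $\xi_0$ other than the root $(1,s_0)$ is the end of exactly one arrow starting in $\xi_0$. Also, every element of $\Gamma$ is the first coordinate of a node of $\xi_0$.

Let $w,w'$ be paths from $s_0$, of lengths $\ell,\ell'$. Extend each by at most $|S|$ edges to an accepting path. The values of the extensions are at distance at most $D=d(\bar w,\bar w')+2|S|$. Applying the properties of $L$ along a geodesic between these values gives $|\ell-\ell'|\le kD+|S|$, and then
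$$d\bigl(w(\ell-t),w'(\ell'-t)\bigr)\le 2kD+|S|\qquad(0\le t\le\min(\ell,\ell')).$$
For a suitable $K$, this is the inequality in (3) for $\xi_0$, for as long as both nodes can be followed backwards.

Let $X$ be the set of limits of sequences $g_n\xi_0$ with $|g_n|\to\infty$. It is nonempty, compact and invariant. Its members are nonempty because $S$ is finite. The root of $g_n\xi_0$ leaves every finite set, and each remaining assertion concerns finitely many nodes at a time. So these assertions pass to the limit. ∎

We call the members of $X$ *forests*. Fix a minimal nonempty closed invariant subset $Y\subset X$.

By a *component* we mean a strongly connected component of $M$ which contains an edge. Its *growth rate* is the spectral radius of its adjacency matrix. This is also the exponential growth rate of the number of its paths of length $n$. A component *appears* if one of its states is the second coordinate of a node of a forest in $Y$. By (1), the same is then true of all its states. The ray of any node of a forest in $Y$ has all but finitely many of its edges in a single component, and that component appears.

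Let $\theta$ be the largest growth rate of a component which appears. Among the appearing components of growth rate $\theta$, choose one, $C$, which cannot be reached in $M$ from any of the others. Fix a state $q$ of $C$. Let $\Lambda$ be the subgroup generated by the values of the loops at $q$, and put
$$F=\bigl\{g\in\Gamma:\ \{\lambda g\lambda^{-1}:\lambda\in\Lambda\}\text{ is finite}\bigr\}.$$
This is a subgroup of $\Gamma$, normalized by $\Lambda$.

A ray is *full* if it lies in $C$, ends at $q$, and contains every finite path of $C$ as a subpath. Since paths in $C$ can be prolonged, each of them then occurs arbitrarily far from the end of the ray.

**Lemma 4.** *Let $\rho$ be a full ray and let $g\in\Gamma$. Then $g\in F$ if and only if the set $\{\rho[t]\,g\,\rho[t]^{-1}:t\ge0\}$ is finite.*

**Proof.** For each state $s$ of $C$, fix a path $p_s$ from $q$ to $s$. Each $\rho[t]$ lies in one of the finitely many cosets $\bar p_s^{\,-1}\Lambda$. So the set is finite when $g\in F$.

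For the converse, let a path $w$ in $C$ from $s$ to $s'$ act on pairs by
$$(s,x)\cdot w=(s',\bar w^{-1}x\bar w).$$
Let $q_t$ be the state of $\rho$ which is $t$ edges from the end, and let
$$\mathcal D=\{(q_t,\ \rho[t]\,g\,\rho[t]^{-1}):t\ge0\}.$$
By assumption $\mathcal D$ is finite. The edge $e_t$ of $\rho$ takes the pair with index $t$ to the pair with index $t-1$. Thus every pair in $\mathcal D$ can be taken to $(q,g)$.

Suppose that some path in $C$ takes $(q,g)$ out of $\mathcal D$. Then every pair in $\mathcal D$ can be taken out of $\mathcal D$. We construct a single path $w$ in $C$, starting at $q$, along which every pair $(q,x)\in\mathcal D$ leaves $\mathcal D$ at some moment. To do so, treat these finitely many pairs in turn. If the next pair has stayed in $\mathcal D$ along the path built so far, prolong the path so as to take its current image out of $\mathcal D$.

Since $\rho$ is full, $w$ occurs in $\rho$. At such an occurrence, a pair $(q,x)\in\mathcal D$ stays in $\mathcal D$ along the whole of $w$. This is a contradiction.

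It follows that the set of elements $\bar l^{\,-1}g\bar l$, with $l$ a possibly empty loop at $q$, is finite. For each loop $l$ at $q$, the map $x\mapsto\bar l^{\,-1}x\bar l$ sends this set injectively into itself, and hence permutes it. So the set is invariant under $\Lambda$, and $g\in F$. ∎

List the nonempty loops at $q$ as $l_1,l_2,\dots$. From now on $\rho$ denotes the full ray $\cdots l_3l_2l_1$, and $\lambda_n\in\Lambda$ is the value of $l_n\cdots l_1$. Put
$$U=\{\xi\in Y:(1,q)\in\xi\},$$
and let $U_n$ be the set of $\xi\in U$ in which the ray of $(1,q)$ ends with $l_n\cdots l_1$. Each of these sets is defined by the presence of finitely many nodes, so it is open and closed in $Y$. The set $U$ is nonempty because $C$ appears.

If $\xi\in U$, then by (1) and (2) the node $(\lambda_n,q)$ belongs to $\xi$, and its ray ends with $l_n\cdots l_1$. Thus
$$\lambda_n^{-1}U\subset U_n.\tag{3.1}$$
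The $U_n$ decrease, so $E=\bigcap_nU_n$ is a nonempty compact set. It consists of the forests in $Y$ which contain $(1,q)$ with ray $\rho$.

The next lemma is the reason for our choice of $C$.

**Lemma 5.** *If $\xi\in E$ and $(g,q)\in\xi$, then the ray of $(g,q)$ is full, and $g$ normalizes $F$.*

**Proof.** Let $\rho'$ be the ray of $(g,q)$. By (3), the elements
$$d_t=\rho[t]\,g\,\rho'[t]^{-1}$$
lie in a finite set $B$. For some $t_0$, all but the last $t_0$ edges of $\rho'$ lie in one appearing component $C'$.

Let $w$ be a path of length $n$ in $C$. It occurs in $\rho$ between positions $t+n$ and $t$, counted from the end, for some $t\ge t_0$. Let $w'$ be the subpath of $\rho'$ between the same positions. Then $w'$ lies in $C'$, and
$$\bar w=\rho[t+n]\,\rho[t]^{-1}=d_{t+n}\,\bar w'\,d_t^{-1}.$$
By Lemma 2, $w$ is determined by $w'$, two elements of $B$ and two states. Hence
$$\#\{\text{paths of length }n\text{ in }C\}\le|B|^2|S|^2\cdot\#\{\text{subpaths of }\rho'\text{ of length }n\text{ lying in }C'\}.\tag{3.2}$$
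So $C'$ has growth rate $\theta$. The ray $\rho'$ leads from $C'$ to $C$, and the choice of $C$ forces $C'=C$. Thus all of $\rho'$ lies in $C$.

Suppose that $\rho'$ omits a path of $C$, of length $r\ge1$. The paths of length $r$ in $C$ are the edges of a strongly connected graph of spectral radius $\theta$, whose vertices are the paths of length $r-1$. By the Perron–Frobenius theorem, deleting an edge from this graph strictly lowers its spectral radius [18, Theorem 4.4.7]. So the number of subpaths of $\rho'$ of length $n$ grows at a rate less than $\theta$, contrary to (3.2). Therefore $\rho'$ is full.

Finally, for any $h\in\Gamma$,
$$\rho[t]\,h\,\rho[t]^{-1}=d_t\,\bigl(\rho'[t]\,g^{-1}hg\,\rho'[t]^{-1}\bigr)\,d_t^{-1}.$$
Applying Lemma 4 to both rays, we find that $h\in F$ if and only if $g^{-1}hg\in F$. ∎

Let $\Gamma_0$ be the normalizer of $F$ in $\Gamma$. Since $Y$ is compact and minimal, there is a finite set $\Phi\subset\Gamma$ with $Y=\bigcup_{\varphi\in\Phi}\varphi U$. Put $m=|\Phi|$.

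**Lemma 6.** *The subgroup $\Gamma_0$ has index at most $m$ in $\Gamma$. The set $\bigcup_{\varphi\in\Phi\cap\Gamma_0}\varphi U$ contains a nonempty compact $\Gamma_0$-invariant set $Y_0$.*

**Proof.** Fix $\xi\in E$. Given $\gamma\in\Gamma$, choose $\varphi\in\Phi$ with $\gamma^{-1}\xi\in\varphi U$. Then $(\gamma\varphi,q)\in\xi$, so $\gamma\varphi\in\Gamma_0$ by Lemma 5. This proves the first assertion. If $\gamma\in\Gamma_0$, it also shows that $\varphi\in\Gamma_0$. As $U$ is closed, we may take $Y_0$ to be the closure of $\Gamma_0\xi$. ∎

## §4. Amenable subgroups of automatic groups.

**Theorem 1.** *Let $\Gamma$ be an infinite automatic group. There are an element $b\in\Gamma$ of infinite order and a normal subgroup $F_0$ of $\Gamma$ with the following properties.*

(a) *Every element of $F_0$ commutes with some positive power of $b$.*

(b) *Every amenable URS of $\Gamma$ lies in a normal subgroup $N\supset F_0$ such that $N/F_0$ is finite.*

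**Remark.** The subgroup $F_0$ cannot be dispensed with. In the direct product of $\mathbf Z$ with a nonabelian free group, the centre is an infinite amenable normal subgroup, so $F_0$ must be infinite.

**Corollary 1.** *Let $\Gamma$ be an automatic group. If $C_\Gamma(z)\in\mathcal C$ for every $z$ of infinite order, then $\Gamma\in\mathcal C$.*

**Proof.** We may assume that $\Gamma$ is infinite. The group $\bigcup_nC_\Gamma(b^{n!})$ is in $\mathcal C$ by Lemma 1(c). It contains $F_0$ as a normal subgroup, so $F_0\in\mathcal C$ by Lemma 1(a). Each $N$ as in Theorem 1 is then in $\mathcal C$ by Lemma 1(b). Now apply Lemma 1(d). ∎

An infinite group is *just-infinite* if all its nontrivial normal subgroups have finite index.

**Corollary 2.** *A just-infinite automatic group is virtually abelian or C\*-simple. In particular, every infinite simple automatic group is C\*-simple.*

**Proof.** If $F_0=1$, then each $N$ as in Theorem 1 is finite, hence trivial, and Kennedy's theorem applies. Otherwise $F_0$ has finite index and is finitely generated. A single positive power of $b$ then centralizes $F_0$. So the normal subgroup $C_\Gamma(F_0)$ also has finite index, and $F_0\cap C_\Gamma(F_0)$ is an abelian subgroup of finite index. ∎

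**Proof of Theorem 1.** We keep the notation of §3. Let $b$ be the value of a nonempty loop at $q$, and let $F_0$ be the intersection of the conjugates of $F$. By Lemma 2, $b$ has infinite order. Since $b\in\Lambda$ and $F_0\subset F$, assertion (a) holds. Let $\mathcal H$ be an amenable URS. We prove (b) in three steps.

*Step 1: For each $H\in\mathcal H$, some limit $H'$ of $\Gamma_0$-conjugates of $H$ satisfies $[H':H'\cap F]\le m^2$.*

The amenable group $H\cap\Gamma_0$ preserves a Borel probability measure $\nu$ on $Y_0$, which we regard as a measure on $Y$. By Lemma 6 there is $\varphi\in\Phi\cap\Gamma_0$ with $\nu(\varphi U)\ge1/m$. Put
$$\gamma_n=\varphi\lambda_n\in\Gamma_0,\qquad H_n=\gamma_n^{-1}H\gamma_n,\qquad \nu_n=(\gamma_n^{-1})_*\nu.$$
Then $\nu_n$ is invariant under $H_n\cap\Gamma_0$. For $j\le n$, (3.1) gives
$$\nu_n(U_j)\ge\nu_n(U_n)=\nu(\varphi\lambda_nU_n)\ge\nu(\varphi U)\ge1/m.$$

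Pass to a subsequence along which $H_n$ converges to a subgroup $H'$ and $\nu_n$ converges weakly to a probability measure $\nu'$. Each element of $H'\cap\Gamma_0$ belongs to $H_n\cap\Gamma_0$ for large $n$, so it preserves $\nu'$. Each $U_j$ is open and closed, so $\nu'(U_j)\ge1/m$. Therefore $\nu'(E)\ge1/m$.

Now suppose that $h\in\Gamma$ and that $\xi\in E\cap hE$. Then $\xi$ contains both $(1,q)$ and $(h,q)$, and these nodes have the same ray $\rho$. By Lemma 3(3), the elements $\rho[t]\,h\,\rho[t]^{-1}$ have bounded length. By Lemma 4, $h\in F$.

Thus elements $h$ from distinct left cosets of $F$ give disjoint sets $hE$. For $h\in H'\cap\Gamma_0$, each of these sets has $\nu'$-measure at least $1/m$. So $[H'\cap\Gamma_0:H'\cap F]\le m$. Since $[\Gamma:\Gamma_0]\le m$, this completes Step 1.

*Step 2: Every $H\in\mathcal H$ satisfies $[H:H\cap F]\le m^2$.*

We first check that the closure of each $\Gamma_0$-orbit in $\mathcal H$ is minimal under $\Gamma_0$. Let $\Gamma_1\le\Gamma_0$ be a normal subgroup of finite index in $\Gamma$, and let $\mathcal K\subset\mathcal H$ be minimal under $\Gamma_1$. There are finitely many translates $\gamma\mathcal K$, and each is minimal under $\Gamma_1$. Their union is closed and $\Gamma$-invariant, so it is $\mathcal H$. Each set $\Gamma_0\gamma\mathcal K$ is closed, and is the $\Gamma_0$-orbit closure of each of its points, as required.

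It follows that $H$ is a limit of $\Gamma_0$-conjugates of the subgroup $H'$ of Step 1. The condition $[H':H'\cap F]\le m^2$ is invariant under conjugation by $\Gamma_0$. It is also closed, since its failure is witnessed by $m^2+1$ elements. So it holds for $H$.

*Step 3: The images of the members of $\mathcal H$ generate a finite normal subgroup of $\Gamma/F_0$.*

By Lemma 6, $F$ has at most $m$ conjugates. Since $\mathcal H$ is invariant, Step 2 holds with any of them in place of $F$. Hence the image of each $H\in\mathcal H$ in $\Gamma/F_0$ has order at most $m^{2m}$.

Choose finitely many elements of $H$ which represent its image. All subgroups sufficiently close to $H$ contain these elements, so their images contain the image of $H$. The members of $\mathcal H$ whose images have the largest order therefore form a nonempty open invariant subset. By minimality this subset is all of $\mathcal H$. So the image is a locally constant function on $\mathcal H$, and takes finitely many values.

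The union of the images is thus a finite, conjugation-invariant set of elements of finite order. By Dicman's lemma, such a set generates a finite normal subgroup. We take $N$ to be the preimage of this subgroup in $\Gamma$. ∎

## §5. C\*-simplicity of biautomatic groups.

We use the following facts about a biautomatic group $\Gamma$.

(A) Subgroups of finite index are biautomatic [7, Theorem 4.1.4]. Centralizers of finite subsets are biautomatic; in particular, the centre is finitely generated [9].

(B) Polycyclic subgroups are virtually abelian [9].

(C) The quotient of $\Gamma$ by a central subgroup is biautomatic [19].

(D) If $\Gamma$ commensurates a finitely generated abelian subgroup $A_0$, then $\Gamma$ has a subgroup of finite index each of whose elements centralizes a subgroup of finite index in $A_0$ [24, Theorem 1.2].

Facts (A) and (C) allow us to apply Theorem 1 repeatedly.

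**Theorem 2.** *Let $\Gamma$ be a biautomatic group with no free abelian subgroup of infinite rank. Then $\Gamma/R(\Gamma)$ is C\*-simple, and every finitely generated subgroup of $R(\Gamma)$ is virtually abelian. In particular, $\Gamma$ is C\*-simple if and only if $R(\Gamma)=1$.*

**Proof.** Call a group $G$ *exceptional* if $G\notin\mathcal C$, or if $R(G)$ has a finitely generated subgroup which is not virtually polycyclic. An exceptional group is infinite. By (B), it is enough to prove that $\Gamma$ is not exceptional.

We claim that every exceptional automatic group $G$ has an element $z$ of infinite order for which $C_G(z)/\langle z\rangle$ is exceptional.

If $G\notin\mathcal C$, Corollary 1 gives $z$ of infinite order with $C_G(z)\notin\mathcal C$. Then $C_G(z)/\langle z\rangle\notin\mathcal C$ by Lemma 1(b).

Suppose instead that $Q\le R(G)$ is finitely generated and not virtually polycyclic. Apply Theorem 1 to the URS $\{R(G)\}$. It shows that $Q\cap F_0$ has finite index in $Q$. So $Q\cap F_0$ is finitely generated, and is centralized by a positive power $z$ of $b$. It lies in the amenable normal subgroup $R(G)\cap C_G(z)$ of $C_G(z)$. Its image in $C_G(z)/\langle z\rangle$ therefore lies in the radical, and this image is not virtually polycyclic. The claim follows.

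Now suppose that $\Gamma$ is exceptional. Put $K_0=\Gamma$ and $Z_0=1$. Using the claim together with (A) and (C), we obtain subgroups
$$Z_0\le Z_1\le Z_2\le\cdots\le K_2\le K_1\le K_0$$
such that each $K_j/Z_j$ is biautomatic and exceptional. Here $Z_j/Z_{j-1}$ is the infinite cyclic subgroup of $K_{j-1}/Z_{j-1}$ given by the claim, and $K_j/Z_{j-1}$ is its centralizer.

For $i\le j$ we have $Z_j\le K_i$, so $Z_0\le\cdots\le Z_j$ is a central series of $Z_j$ with infinite cyclic factors. Thus $Z_j$ is finitely generated, torsion-free and nilpotent. By (B) it is virtually abelian. Roots are unique in a torsion-free nilpotent group, so $Z_j$ is abelian. Hence $Z_j\cong Z_{j-1}\oplus\mathbf Z$, and $\bigcup_jZ_j$ is free abelian of infinite rank. This contradicts the hypothesis. ∎

**Theorem 3.** *Let $\Gamma$ be a biautomatic group of finite rational cohomological dimension. Then $R(\Gamma)$ is finitely generated and virtually abelian, and $\Gamma/R(\Gamma)$ is C\*-simple. The group $\Gamma$ is C\*-simple if and only if all its nontrivial conjugacy classes are infinite.*

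**Proof.** Let $\delta$ be the dimension, and write $R=R(\Gamma)$. Free abelian subgroups have rank at most $\delta$, so Theorem 2 applies. Automatic groups are of type $FP_\infty$ [1], and a group of type $FP_\infty$ and finite rational cohomological dimension has a bound on the orders of its finite subgroups [14]. Let $c$ be such a bound for $\Gamma$.

We first show that every finitely generated $Q\le R$ has a free abelian subgroup of index at most $n$, where $n$ depends only on $c$ and $\delta$. By Theorem 2, $Q$ has a normal subgroup $\mathbf Z^r$ of finite index, with $r\le\delta$. Let $Q_1$ be its centralizer in $Q$. Then $Q/Q_1$ is a finite subgroup of $GL(r,\mathbf Z)$, so its order is bounded in terms of $\delta$.

The centre of $Q_1$ has finite index, so its commutator subgroup is finite by Schur's theorem. Hence the torsion elements of $Q_1$ form a finite normal subgroup $T$, and $Q_1/T\cong\mathbf Z^r$. The centralizer $Q_2$ of $T$ in $Q_1$ has index at most $c!$. Commutators in $Q_2$ are central and have order dividing $c!$. So $x\mapsto x^{2\cdot c!}$ is an endomorphism of $Q_2$ with kernel $T\cap Q_2$. Its image is free abelian, and has index at most $c\,(2\cdot c!)^\delta$ in $Q_2$. This gives the bound $n$.

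Put $e=n!$. The $e$-th powers in each such $Q$ generate a free abelian subgroup of index at most $ne^\delta$. Let $A$ be the subgroup generated by the $e$-th powers in $R$. It is normal in $\Gamma$, and is torsion-free abelian of rank at most $\delta$. The finitely generated subgroups of $R/A$ have order at most $ne^\delta$, so $R/A$ is finite.

Choose a finitely generated subgroup $A_0\le A$ of full rank. It is commensurated by $\Gamma$. Since $A$ is torsion-free, an automorphism of $A$ which fixes a subgroup of finite index in $A_0$ pointwise is the identity. By (D), $C_\Gamma(A)$ has finite index in $\Gamma$. The group $A$ is central in $C_\Gamma(A)$, so it is finitely generated by (A). Thus $R$ is finitely generated and virtually abelian.

If $R\ne1$, then either $R$ is finite, or $A$ is nontrivial and has a centralizer of finite index. In both cases $\Gamma$ has a nontrivial finite conjugacy class. Conversely, a finite conjugacy class generates a virtually abelian normal subgroup, so it lies in $R$. The last assertion now follows from Theorem 2. ∎

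**Remark.** A group which acts properly on a contractible complex of finite dimension has finite rational cohomological dimension. Theorem 3 therefore applies to the $\widetilde A_n$-groups of [3], to uniform lattices in buildings of every type [21], to systolic groups [11] and to Helly groups [4]. By (A), it also applies to the centralizer of any finite subset of one of these groups.
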